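\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}

\title{The Boltzmann-Grad limit of a finite system of hard spheres\\
in a torus or a box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fixed number $N$ of hard spheres of diameter $\eps$ move in a torus or a box of
dimension $d\ge2$. We find the limit of their motion as $\eps\to0$, on the time
scale $\eps^{1-d}$ of the collisions. The known case, two spheres in a torus, is
the periodic Lorentz gas. For every $N$ the velocities, together with finitely many
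free path lengths and impact parameters, converge to an explicit Markov process.
The velocities alone do not follow Kac's walk. For equal masses in a torus,
however, their law is at most a constant times that of the walk, uniformly in $N$.
In a box, infinite-time averages approach microcanonical averages.

\medskip
\noindent\textbf{R\'esum\'e. La limite de Boltzmann-Grad d'un syst\`eme fini de
sph\`eres dures dans un tore ou une bo\^ite.}
Pour un nombre fix\'e de sph\`eres dures de diam\`etre $\eps\to0$, on d\'etermine
la dynamique limite \`a l'\'echelle de temps $\eps^{1-d}$. C'est un processus de
Markov sur un espace des phases \'etendu. On le compare \`a la marche de Kac, et
l'on en d\'eduit une forme asymptotique de l'hypoth\`ese ergodique dans une bo\^ite.
\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}

Un syst\`eme de $N$ sph\`eres dures, dans un tore ou dans une bo\^ite, \'equivaut
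\`a un point mobile parmi des cylindres minces: voir (\ref{Table}). \`A chaque
cylindre on attache une horloge, form\'ee de la distance qui reste \`a parcourir
pour l'atteindre et du param\`etre d'impact correspondant. Ces horloges se lisent
sur les r\'eseaux (\ref{Lattice}). Consid\'er\'es comme fonctions de la vitesse,
ceux-ci ont pour mesure de Young limite un produit de mesures de Haar
(Th\'eor\`eme \ref{T-Young}).

Le r\'esultat principal (Th\'eor\`eme \ref{T-Main}) affirme que le couple form\'e
de la vitesse et des horloges converge vers un processus de Markov, dont
l'\'equation cin\'etique est (\ref{Kinetic}). Aucune hypoth\`ese d'ind\'ependance
n'est faite. La loi limite des r\'eseaux cr\'e\'es par une collision, sachant le
pass\'e, est absolument continue gr\^ace au th\'eor\`eme de Liouville. Elle est aussi
invariante par un flot unipotent ergodique, ce qui la d\'etermine.

Les deux derni\`eres sections contiennent la comparaison avec la marche de Kac
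(Th\'eor\`eme \ref{T-Kac}) et la convergence des moyennes temporelles
(Th\'eor\`eme \ref{T-Erg}).

\section{The hard sphere gas}

Consider $N\ge2$ spheres of diameter $\eps$ and masses $m_1,\dots,m_N$ in dimension
$d\ge2$, which move freely and collide elastically. Their centers $q_i$ lie either
in the torus $\R^d/\Z^d$ or in the box $[0,1]^d$, on whose faces they are reflected.
We keep $N$ fixed and let $\eps\to0$, so that collisions are separated by times of
order $\eps^{1-d}$. The problem is to find the law of the velocities on that time
scale.

The classical model for these velocities is the random walk postulated by Kac
\cite{Kac}, in which each pair collides at a rate proportional to its relative
speed. The derivations of the Boltzmann equation by Lanford \cite{Lanford} and, for
long times, by Deng, Hani and Ma \cite{DHM} do not say whether this model is right
for fixed $N$. They concern $N$ of order at least $\eps^{1-d}$, where a given pair
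hardly ever meets twice. Here the same pairs meet again and again.

For $N=2$ in a torus, the relative motion is the periodic Lorentz gas. Its limit
does not obey the linear Boltzmann equation \cite{Golse}. Caglioti and Golse
\cite{CG} found a replacement when $d=2$. They showed that the transfer map from one
obstacle to the next has a Young measure limit which does not depend on the
direction. They then added the next free path length and impact parameter to the
phase space, and obtained a closed equation under an independence hypothesis.
Marklof and Str\"ombergsson \cite{MS1,MS2} proved the limit theorem unconditionally,
in every dimension, by means of random lattices. Related work treats unions of
lattices \cite{MS4}, polyhedral scatterers \cite{LM} and hitting times for
integrable flows \cite{DMS}. We know of no such theorem for three or more spheres.

Theorem \ref{T-Main} below solves the problem for all $N$, all $d$ and all masses,
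in both containers. We follow the plan of \cite{CG} and use the lattices of
\cite{MS1}. The new difficulty is the analogue of the independence hypothesis. In a
torus, a collision supplies only $d-1$ fresh parameters but changes $2N-3$ relative
motions, while the other pairs keep their memory. This is overcome in Proposition
\ref{P-Indep}.

\smallskip
It is convenient to work with the cylindric billiards of Sz\'asz \cite{Szasz}. Let
$\T=\R^D/\Lambda$ be a flat torus and $\cC$ a finite set. For $c\in\cC$, let $r_c>0$
and let $\pi_c$ be the orthogonal projection onto a subspace $E_c$ of dimension $d$.
We assume that the $E_c$ are pairwise distinct and that $\Lambda_c=\pi_c\Lambda$ is a
lattice in $E_c$, of covolume $|\Lambda_c|$. A point moves, with specular
reflections, in
\begin{equation}\label{Table}
Q_\eps=\{x\in\T\,|\,\mathrm{dist}(\pi_cx,\Lambda_c)>\eps r_c\text{ for all }c\in\cC\}.
\end{equation}
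This flow is defined almost everywhere on $Q_\eps\times\R^D$ and preserves
$dx\,dv$. We write $T$ for the physical time, $t=\eps^{d-1}T$ for the rescaled time,
and $(x_\eps(t),v_\eps(t))$ for the right-continuous trajectory.

For spheres in a torus, take $x=(\sqrt{m_i}\,q_i)_i$, with one cylinder
$\mathrm{dist}(q_i-q_j,\Z^d)\le\eps$ for each pair $i<j$. The box unfolds to
$\R^d/2\Z^d$, as in \cite{SimBox}. There is then one cylinder
$\mathrm{dist}(q_i-\sigma q_j,2\Z^d)\le\eps$ for each pair and each diagonal matrix
$\sigma$ with entries $\pm1$.

We write $c'\perp c$ if $E_{c'}\perp E_c$, and $c'\sim c$ if $c'\ne c$ and
$E_{c'}\not\perp E_c$. For spheres in a torus, $c'\sim c$ means that the two pairs
have exactly one sphere in common.

\section{The transfer map}

For each $c$, choose an isometry $K_c(v):E_c\to\R\times\R^{d-1}$ which sends
$\pi_cv/|\pi_cv|$ to $(1,0)$ and is a smooth function of this direction, except at
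one point of the sphere. All the $K_c$ are smooth on an open cone $\cV\subset\R^D$ of
full measure. Let $B$ be the open unit ball of $\R^{d-1}$, and set
\[
\kappa=|B|,\qquad a_c(v)=r_c^{d-1}|\pi_cv|/|\Lambda_c|.
\]

Follow the straight line $x+Tv$, ignoring the other cylinders, until it first enters
the cylinder $c$. Let $T>0$ be the entry time and $\omega\in E_c$ the outward unit
normal to the cylinder at the entry point. The \emph{clock} of $c$ is the pair
$(s_c,h_c)\in(0,\infty)\times B$ given by
\begin{equation}\label{Clock}
s_c=\eps^{d-1}a_c(v)T,\qquad K_c(v)\omega=-\bigl(\sqrt{1-|h_c|^2},\,h_c\bigr).
\end{equation}
The transfer map is $\mathcal T_\eps(x,v)=(s_c,h_c)_{c\in\cC}$.

Between collisions, $h_c$ is constant and $ds_c/dt=-a_c(v)$. When $s_c$ reaches $0$
we say that the clock rings. A collision then occurs, whose outgoing velocity $v^+$
and exit parameter $h^+\in B$ are given by
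\begin{equation}\label{Coll}
v^+=v-2(v\cdot\omega)\omega,\qquad K_c(v^+)\omega=\bigl(\sqrt{1-|h_c|^2},\,h^+\bigr).
\end{equation}
The clocks of the cylinders $c'\perp c$ are unaffected, since $\pi_{c'}v^+=\pi_{c'}v$.

To describe the other clocks, put
$\Delta_c=\mathrm{diag}\bigl((\eps r_c)^{d-1}/|\Lambda_c|,\ (\eps r_c)^{-1}I_{d-1}\bigr)$ and
\begin{equation}\label{Lattice}
L_c(x,v)=\Delta_cK_c(v)(\Lambda_c-\pi_cx),\qquad L^0_c(v)=\Delta_cK_c(v)\Lambda_c.
\end{equation}
These are an affine lattice and a lattice of covolume $1$ in $\R\times\R^{d-1}$. In
these coordinates the projected particle runs along the first axis. The obstacles
are ellipsoids centered at the points of $L_c$, of transverse radius $1$ and
thickness $O(\eps^d)$.

Let $\Theta(L)$ be the point of $L\cap((0,\infty)\times B)$ with least first
coordinate. Outside degenerate cases, which are dealt with in Lemma \ref{L-Reg}, the
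clock of $c$ is $\Theta(L_c)+(O(\eps^d),0)$. Just after a collision with $c$ itself,
it is $\Theta(L^0_c-(0,h^+))+(O(\eps^d),0)$.

We need to know how the lattices respond to a small change of velocity. Set
\[
E_c(v)=E_c\cap v^\perp,\qquad
b_c(v,e)=\frac{|\Lambda_c|}{r_c^d\,|\pi_cv|}\,\bigl(K_c(v)\pi_ce\bigr)_\perp ,
\]
where the subscript $\perp$ selects the last $d-1$ coordinates. Thus $b_c(v,e)=0$ if
and only if $e\perp E_c(v)$. For $b\in\R^{d-1}$, let $u(b)$ be the shear
$(s,y)\mapsto(s,y-sb)$.

\begin{lemma}\label{L-Var}
Under an infinitesimal variation $(\delta x,\delta v)$, the set $L_c$ is moved by the
infinitesimal affine map
\[
(s,y)\mapsto\bigl(0,\,-s\,b_c(v,\eps^{-d}\delta v)\bigr),
\]
up to an affine map with coefficients $O(|\delta v|+|\delta x|/\eps)$. The same holds
for $L_c^0$. The bound is uniform for $v$ in compact subsets of $\cV$.
\end{lemma}

\begin{proof}
The translation part is $-\Delta_cK_c\pi_c\delta x=O(|\delta x|/\eps)$. The linear
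part is $\Delta_c(\delta K_c\,K_c^{-1})\Delta_c^{-1}$. The matrix
$\delta K_c\,K_c^{-1}$ is $O(|\delta v|)$, with first column
$(0,-(K_c\pi_c\delta v)_\perp/|\pi_cv|)$. Conjugation by $\Delta_c$ multiplies this
column by $|\Lambda_c|(\eps r_c)^{-d}$ and enlarges no other entry.
\end{proof}

\begin{lemma}\label{L-Gen}
For almost every $v$ and all $c\ne c'$:

(i) $E_c(v)\neq E_{c'}(v)$;

(ii) if $c'\sim c$, then $E_c(v)$ is not orthogonal to $E_{c'}(v)$.
\end{lemma}

\begin{proof}
Equality in (i) forces $E_c\cap E_{c'}=E_c(v)$. Then $v$ is orthogonal to a fixed
nonzero subspace.

For (ii), the product of the orthogonal projections onto $E_c(v)$ and $E_{c'}(v)$ is
a rational function of $v$ on $\{\pi_cv\ne0,\ \pi_{c'}v\ne0\}$. It is enough to find
one point of this set where it is nonzero. Choose $e\in E_c\setminus E_{c'}$ and
$e'\in E_{c'}\setminus E_c$ with $e\cdot e'\ne0$. Neither $E_c$ nor $E_{c'}$ lies in
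the span of $e$ and $e'$. Hence some $v$ orthogonal to $e$ and $e'$ has $\pi_cv\ne0$
and $\pi_{c'}v\ne0$, and this $v$ works.
\end{proof}

\section{The Boltzmann-Grad limit of the transfer map}

Let $\mu$ and $\mu^0$ be the Haar probability measures on the spaces of affine
lattices and of lattices of covolume $1$ in $\R^d$. We use three known facts.
\begin{itemize}
\item[(a)] \cite[Section 5]{MS1} Suppose that the direction of $\pi_cv$ has a fixed
absolutely continuous law. As $\eps\to0$, the law of $L_c^0(v)$ tends to $\mu^0$. For
fixed $x$ with $\pi_cx\notin\mathbf Q\Lambda_c$, the law of $L_c(x,v)$ tends to $\mu$.
\item[(b)] \cite{HM} For $b\ne0$, the map $u(b)$ is mixing for $\mu$ and for $\mu^0$,
because $SL_d(\R)$ acts ergodically on both spaces. A finite Cartesian product of
such maps is therefore ergodic.
\item[(c)] \cite{Siegel} The mean number of points in a Borel set under $\mu$, or of
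nonzero points under $\mu^0$, is the volume of the set.
\end{itemize}

The first theorem says that the lattices of the different cylinders have a joint
Young measure limit, which is a product measure independent of $v$.

\begin{theorem}\label{T-Young}
Fix $\bar x\in\T$, $y\in\R^D$ and $\cC'\subset\cC$. For each $c\in\cC'$, let
$\widetilde L_c(v)$ be either $L_c^0(v)$ or, provided that
$\pi_c\bar x\notin\mathbf Q\Lambda_c$, the affine lattice $L_c(\bar x+\eps y,v)$. Put
$\mu_c=\mu^0$ or $\mu_c=\mu$ accordingly. If $v$ has any probability density $\rho$,
then the law of $(v,(\widetilde L_c(v))_{c\in\cC'})$ tends to
$\rho\,dv\otimes\bigotimes_{c\in\cC'}\mu_c$ as $\eps\to0$.
\end{theorem}

\begin{proof}
Apply (a) to all densities of $v$. This shows that each pair $(v,\widetilde L_c)$ has
limit law $\rho\,dv\otimes\mu_c$. Indeed the term $\eps y$ only translates the affine
lattice by a vector which converges, locally uniformly in $\cV$, and $\mu$ is
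translation invariant.

The joint laws are therefore tight. Let $\rho(v)\,dv\,\lambda_v$ be a limit point.
For almost every $v$, the marginals of $\lambda_v$ are the $\mu_c$. Replacing $v$ by
$v+\eps^de$ changes $\rho$ by $o(1)$ in $L^1$. By Lemma \ref{L-Var}, $\lambda_v$ is
thus invariant under $(u(b_c(v,e)))_{c\in\cC'}$. For almost every $v$ this holds for
a countable dense set of $e\in\R^D$, and so for all $e$.

We show by induction on $|\cC''|$ that the marginal of $\lambda_v$ on any
$\cC''\subset\cC'$ is the product measure. Pick $c\in\cC''$. By Lemma
\ref{L-Gen}(i), there is an $e$ with $b_c(v,e)=0$ and $b_{c'}(v,e)\neq0$ for all
$c'\ne c$. The corresponding map fixes the coordinate $c$. It is ergodic on the other
coordinates of $\cC''$, by (b) and the induction hypothesis. The mean ergodic theorem
then shows that the coordinate $c$ is independent of the others.
\end{proof}

The limit laws of the clocks are those of the Lorentz gas. Let $p(s,h)$ be the
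density of $\Theta(L)$ under $\mu$. Let $p_0(s,h|h')$ be the density of
$\Theta(L-(0,h'))$ under $\mu^0$; for $d=2$ this corresponds to the transition
probability of \cite{CG}. Let $S(\ell)$ be the $\mu$-probability that
$(0,\ell)\times B$ contains no point of $L$. We have
\begin{equation}\label{Bounds}
1-\kappa s\le p(s,h)\le1,\qquad
\frac{1-2^{d-1}\kappa s}{\zeta(d)}\le p_0(s,h|h')\le1,\qquad
S(\ell)\le\frac1{1+\kappa\ell}.
\end{equation}

The existence of the densities and their upper bounds follow from (c). The lower
bound on $p_0$ is \cite[Theorem 1.1]{MS3}. Seen from one of its points, an affine
lattice of law $\mu$ has law $\mu^0$. With (c), this gives the lower bound on $p$. It
also shows that the number of points in a set of volume $V$ has second moment
$V+V^2$, so the bound on $S$ follows from the Cauchy-Schwarz inequality. Finally $p$
has mass $1$ by this bound, and $p_0$ has mass $1$ by Minkowski's theorem.

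\section{The Boltzmann-Grad limit of the hard sphere dynamics}

Let $f^{in}$ be a probability density on $\T\times\R^D$. Define a Markov process
$Z(t)=(v,(s_c,h_c)_{c\in\cC})(t)$ as follows.
\begin{itemize}
\item At $t=0$, the velocity has density $\int f^{in}dx$, each clock has density $p$,
and all these variables are independent.
\item Each $s_c$ decreases at speed $a_c(v)$. When the clock of $c$ rings, $v$ jumps to
the velocity $v^+$ given by (\ref{Clock}) and (\ref{Coll}).
\item At that moment, the clock of $c$ is redrawn with density $p_0(\cdot|h^+)$ and the
clock of each $c'\sim c$ is redrawn with density $p$, all independently. The clocks
of the $c'\perp c$ are kept.
\end{itemize}
Every draw has a density. By induction, the successive velocities have absolutely
continuous laws and two clocks almost surely never ring together. We shall see that
the jump times do not accumulate.

The forward Kolmogorov equation of this process is
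\begin{equation}\label{Kinetic}
\Bigl(\partial_t-\sum_ca_c(v)\partial_{s_c}\Bigr)F
=\sum_ca_c(v)\prod_{c'\sim c}p(s_{c'},h_{c'})
\int_Bp_0(s_c,h_c|h')\,F_c(t,v^-,h^-)\,dh'.
\end{equation}
Here $(v^-,h^-)$ is the pair which a collision with $c$ sends to $(v,h')$. The
function $F_c$ is $F$ taken at $(s_c,h_c)=(0,h^-)$ and integrated over the clocks of
the $c'\sim c$. It still depends on the clocks of the $c'\perp c$. The proofs below
use the process rather than the equation.

\begin{theorem}\label{T-Main}
Let the initial state have density proportional to $f^{in}$ on $Q_\eps\times\R^D$. As
$\eps\to0$, the process
\[
Z_\eps(t)=\bigl(v_\eps(t),\mathcal T_\eps(x_\eps(t),v_\eps(t))\bigr),\qquad t\ge0,
\]
converges in law to $Z$ for the Skorokhod topology. Moreover, if $\varphi(x,v)$ is
bounded and continuous and $\bar\varphi(v)$ is its mean over $\T$, then for every
$t_*>0$
\begin{equation}\label{Positions}
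\int_0^{t_*}\varphi(x_\eps(t),v_\eps(t))\,dt\longrightarrow
\int_0^{t_*}\bar\varphi(v(t))\,dt\quad\text{in law.}
\end{equation}
\end{theorem}

Both laws depend continuously on $f^{in}\in L^1$ in total variation. We may
therefore assume that $f^{in}\in C_c^\infty$.

Let $z_0=(x_0,v_0)$ be the initial state. Let $z_k=(x_k,v_k)$ be the state just after
the $k$-th collision. This collision has cylinder $c_k$ and normal $\omega_k$, and
occurs at time $T_k=\eps^{1-d}t_k$. We record the lattices created at each step:
\[
Y_0=(L_c(z_0))_{c\in\cC},\qquad
Y_k=\bigl(L^0_{c_k}(v_k),\,(L_c(z_k))_{c\sim c_k}\bigr)\quad(k\ge1).
\]
The \emph{history} is $H_n^\eps=(z_0,Y_0,\dots,Y_n)$, where $Y_k$ carries the label
$c_k$. Put $\nu_c=\mu^0\otimes\bigotimes_{c'\sim c}\mu$.

The process $Z$ can be built from a random history $H_n$ of the same form. Draw $z_0$
with density $f^{in}$ and, independently, $Y_0$ with law $\mu^{\otimes\cC}$. Read the
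clocks with $\Theta$, which determines $c_1$, $t_1$ and $v_1$. Then draw $Y_1$ with
law $\nu_{c_1}$, and continue in this way.

A history $(z_0,Y_0,\dots,Y_{n-1})$ thus determines $n$ collisions. We call it
\emph{regular} if the following conditions hold.
\begin{itemize}
\item Its labels are those produced by these rules, $v_0,\dots,v_n$ lie in $\cV$, and
exactly one clock rings at each of the $n$ collisions.
\item Whenever a clock $(s,h)=\Theta(L)$ is read, the closed cylinder
$[0,s]\times\bar B$ contains no other point of $L$, except for the point $(0,-h^+)$
when $L=L^0_c-(0,h^+)$.
\end{itemize}
Regular histories form an open set, on which the clocks and the $n$ collisions are
continuous functions. By (c), $H_{n-1}$ is almost surely regular.

\begin{lemma}\label{L-Reg}
Let $\mathcal K$ be a compact set of regular histories. For small $\eps$, the set
$\Omega_\eps=\{z_0\,|\,H^\eps_{n-1}\in\mathcal K\}$ is compact, and
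$(T_k,z_k)_{k\le n}$ is a smooth function of $z_0$ near $\Omega_\eps$. On
$\Omega_\eps$, the true cylinders, normals and velocities are those read from the
history. The times $t_k$ $(k\le n)$ and the clocks at the times $t_k$ $(k<n)$ differ
from those read from the history by $O(\eps^d)$. The quantities $t_k-t_{k-1}$ and
$|v_{k-1}\cdot\omega_k|$ lie between two positive constants independent of $\eps$.
\end{lemma}

\begin{proof}
By compactness, regularity holds with a uniform margin $\alpha>0$. Each clock has
$s\ge\alpha$ and $|h|\le1-\alpha$, and no further lattice point lies in
$[-\alpha,s+\alpha]\times(1+\alpha)\bar B$. When a clock rings, the others are at
least $\alpha$.

The obstacles have thickness $O(\eps^d)\ll\alpha$, and a straight line does not meet
again a convex obstacle which it has just left. Suppose that the data up to
$Y_{k-1}$ have these margins. Then the next flight meets no cylinder tangentially.
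It ends transversally, on the predicted cylinder only and with the predicted impact
parameter. By the implicit function theorem, $T_k$, $z_k$ and $Y_k$ are smooth near
$z_0$. Induction on $k$ gives all the assertions except compactness. The same
induction, applied at a limit of points of $\Omega_\eps$, shows that $\Omega_\eps$ is
closed.
\end{proof}

The next statement takes the place of the independence hypothesis of \cite{CG}.

\begin{proposition}\label{P-Indep}
For every $n\ge0$, $H_n^\eps$ converges in law to $H_n$.
\end{proposition}

\begin{proof}
For $n=0$, apply Theorem \ref{T-Young} at almost every $x_0$. Assume the result for
$n-1$. Fix $c\in\cC$ and a smooth function $G\ge0$ whose support $\mathcal K$ is a
compact set of regular histories with $c_n=c$. Define a measure $\lambda_\eps$ by
\[
\int\Phi\,d\lambda_\eps=\int f^{in}(z_0)\,G(H^\eps_{n-1})\,\Phi(v_n,Y_n)\,dz_0 .
\]
We will show that this family is tight and that each limit point $\lambda$ is the
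product of its $v$-marginal with $\nu_c$. This gives
\[
\mathbf E\bigl[G(H^\eps_{n-1})\Phi(Y_n)\bigr]\longrightarrow
\mathbf E\bigl[G(H_{n-1})\bigr]\int\Phi\,d\nu_c ,
\]
which proves the proposition because $H_{n-1}$ is almost surely regular. All the
estimates below are uniform on the set $\Omega_\eps$ of Lemma \ref{L-Reg}.

\medskip
\noindent\emph{Step 1: $\lambda$ is absolutely continuous.}
On $\Omega_\eps$ we have $t_n\le t_*$ and $|v_n|\le v_*$ for some constants $t_*$ and
$v_*$. Let $A$ be a set of outgoing states on the cylinder $c$, and let $d\Sigma$ be
surface measure. Invariance of the Liouville measure gives the flux formula
\begin{equation}\label{Flux}
\int\#\{k\ge1\,|\,t_k\le t_*,\ z_k\in A\}\,dz_0
=t_*\,\eps^{1-d}\int_A(v\cdot\omega)\,d\Sigma\,dv .
\end{equation}
Write a point of the cylinder as $\bar x+\eps r_c\omega$, with $\bar x$ in the
subtorus $(E_c^\perp+\Lambda)/\Lambda$. Then $\eps^{1-d}d\Sigma$ is a constant
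multiple of $d\bar x\,d\omega$. So $\lambda_\eps$ is at most a constant times the
image of $\mathbf 1_{|v|\le v_*}\,d\bar x\,d\omega\,dv$ under
\[
(\bar x,\omega,v)\mapsto
\bigl(v,\ L^0_c(v),\ (L_{c'}(\bar x+\eps r_c\omega,v))_{c'\sim c}\bigr).
\]
For $c'\ne c$ we have $\pi_{c'}E_c^\perp\neq0$. Hence
$\pi_{c'}\bar x\notin\mathbf Q\Lambda_{c'}$ for almost every $\bar x$. Theorem
\ref{T-Young} now shows that the $\lambda_\eps$ are tight and that
\begin{equation}\label{Dom}
\lambda\le C\,dv\otimes\nu_c .
\end{equation}

\medskip
\noindent\emph{Step 2: the front issued from $x_0$.}
We use Sinai's convex fronts \cite{Sinai}. Keep $x_0$ fixed and vary $v_0$. Let
$\xi(T)$ and $\eta(T)$ be the variations of position and velocity at a fixed physical
time $T$. Then $\xi(0)=0$, and between collisions $\dot\xi=\eta$ and $\dot\eta=0$.

At the $k$-th collision write $v=v_{k-1}$ and $\omega=\omega_k$, and set
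\[
R_k=I-2\omega\omega^{\mathsf T},\qquad
P_k=I-\frac{v\,\omega^{\mathsf T}}{v\cdot\omega},\qquad
\Gamma_k=\frac{2|v\cdot\omega|}{\eps r_{c_k}}\,P_k^{\mathsf T}\pi_{c_k}P_k\ \ge0 .
\]
Differentiating the collision condition and (\ref{Coll}) gives
\begin{equation}\label{Jacobi}
\begin{gathered}
\delta T_k=-\frac{\omega\cdot\xi^-}{\omega\cdot v},\qquad
\delta x_k=P_k\xi^-,\qquad
\delta\omega=\frac{\pi_{c_k}P_k\xi^-}{\eps r_{c_k}},\qquad \xi^+=R_k\xi^-,\\
\eta^+=R_k\eta^--2(v\cdot\delta\omega)\omega-2(v\cdot\omega)\delta\omega
=R_k(\eta^-+\Gamma_k\xi^-).
\end{gathered}
\end{equation}
Therefore $\xi\cdot\eta\ge0$ at all times. It follows that $|\xi|$ is nondecreasing,
and that at the end of each flight $|\xi|$ is at least $|\eta|$ times the duration of
the flight. Our flights last at least a constant times $\eps^{1-d}$, and
$\omega_k=(v_k-v_{k-1})/|v_k-v_{k-1}|$. So every variation with $|\xi(T_n^-)|=1$
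satisfies
\begin{equation}\label{Back}
\begin{gathered}
|\delta v_k|+|\delta\omega_k|=O(\eps^{d-1})\quad(k<n),\qquad
|\delta\omega_n|=O(\eps^{-1}),\\
|\delta x_k|+|\delta T_k|=O(1)\quad(k\le n).
\end{gathered}
\end{equation}

Prolong the last flight by setting $X_T=x_{n-1}+(T-T_{n-1})v_{n-1}$, and let
$J_T=\partial X_T/\partial v_0$. For $T>T_{n-1}$ this matrix is invertible, by the
growth of $|\xi|$. Fix a point of $\Omega_\eps$ and freeze $T$ at the value that
$T_n$ takes there. We use $X=X_T$ as a local coordinate in place of $v_0$, and claim
that at this point
\begin{equation}\label{Dist}
\nabla_X\log|\det J_T|=O(\eps^{-1}).
\end{equation}

Let $\tau_0,\dots,\tau_{n-1}$ be the rescaled durations of the flights, the last one
being stopped at time $T$. At the end of the $k$-th flight we have
$\eta=\eps^{d-1}A_k\xi$. Here $A_1=I/\tau_0$ and
\[
M_k=R_k(A_k+\eps^{1-d}\Gamma_k)R_k,\qquad A_{k+1}=M_k(I+\tau_kM_k)^{-1}.
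\]
These matrices are symmetric and nonnegative, with $\|A_{k+1}\|\le1/\tau_k$. Moreover
\[
|\det J_T|=(\eps^{1-d}\tau_0)^D\prod_{k=1}^{n-1}\det(I+\tau_kM_k).
\]
The matrix $\eps^{1-d}\Gamma_k$ is $\eps^{-d}$ times a smooth function of
$(v_{k-1},\omega_k)$. For a unit variation of $X$ and $k<n$, (\ref{Back}) therefore
gives $\delta\tau_k=O(\eps^{d-1})$ and
$\|\delta M_k\|\le\|\delta A_k\|+O(\eps^{-1})$. Put $U_k=(I+\tau_kM_k)^{-1}$, which
has norm at most $1$. Then
\begin{align*}
\delta A_{k+1}&=U_k\,\delta M_k\,U_k-\delta\tau_k\,A_{k+1}^2,\\
\delta\log\det(I+\tau_kM_k)&=\tau_k\,\mathrm{tr}(U_k\,\delta M_k)
+\delta\tau_k\,\mathrm{tr}A_{k+1}.
\end{align*}
By induction on $k$, both expressions are $O(\eps^{-1})$. This proves (\ref{Dist}).

\medskip
\noindent\emph{Step 3: $\lambda$ is invariant under shears.}
We construct a vector field which moves $Y_n$ by an amount of order $1$, and changes
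the earlier history and the measure $dv_0$ very little. Fix $e_0\in E_c$ and let
$e(v)$ be its orthogonal projection onto $E_c(v)$. With $e=e(v_n)$, set
\[
y=-r_c\,\frac{e-(e\cdot\omega_n)\omega_n}{2\,v_{n-1}\cdot\omega_n},\qquad
W=\eps^{d+1}\,\bigl(J_T|_{T=T_n}\bigr)^{-1}y .
\]
Then $W$ is a smooth vector field in the variable $v_0$, defined near $\Omega_\eps$.

Along $W$ we have $\xi(T_n^-)=\eps^{d+1}y$. By (\ref{Back}), for $k<n$,
\[
\delta v_k=O(\eps^{2d}),\qquad\delta x_k=O(\eps^{d+1}).
\]
Lemma \ref{L-Var} then gives
\begin{equation}\label{Past}
W\cdot\nabla_{v_0}\bigl(f^{in}\,G(H^\eps_{n-1})\bigr)=O(\eps^d).
\end{equation}

Next, $y$ lies in $E_c$ and is orthogonal to $\omega_n$. Hence
$\delta x_n=\eps^{d+1}y$ and $\delta\omega_n=\eps^dy/r_c$. The relation
$e\cdot v_n=0$ reads $e\cdot v_{n-1}=2(v_{n-1}\cdot\omega_n)(e\cdot\omega_n)$.
Inserting these formulas in (\ref{Jacobi}), we find
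\[
\delta v_n=\eps^de+O(\eps^{2d}).
\]
Consider the flow, with time $\theta$, which fixes $v$ and applies
$u(\theta\,b_{c'}(v,e(v)))$ to the lattice of index $c'$, for $c'=c$ and for each
$c'\sim c$. Let $\mathcal D$ be its generator. Let $\Phi$ be smooth, with compact
support in $\{v\in\cV\}$. By Lemma \ref{L-Var},
\begin{equation}\label{Future}
W\cdot\nabla_{v_0}\bigl(\Phi(v_n,Y_n)\bigr)=(\mathcal D\Phi)(v_n,Y_n)+O(\eps^d).
\end{equation}

Finally, in the coordinate $X$ of Step 2, the field $W$ is $\eps^{d+1}y_T$, where
\[
y_T=y+(T-T_n)\,\frac{\partial v_{n-1}}{\partial v_0}\bigl(J_T|_{T=T_n}\bigr)^{-1}y .
\]
The factor $T-T_n$ vanishes at the chosen point, and $y$ is a smooth function of
$(v_{n-1},\omega_n)$. So (\ref{Back}) gives $\nabla_Xy_T=O(\eps^{-1})$ there. Since
$dv_0=|\det J_T|^{-1}dX$, we obtain from (\ref{Dist})
\begin{equation}\label{Div}
\mathrm{div}_{v_0}W
=\eps^{d+1}\bigl(\mathrm{div}_Xy_T-y_T\cdot\nabla_X\log|\det J_T|\bigr)=O(\eps^d).
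\end{equation}

By Lemma \ref{L-Reg}, the field $f^{in}G\,\Phi\,W$, extended by zero, is smooth with
compact support. The integral of its divergence is zero. Together with (\ref{Past}),
(\ref{Future}) and (\ref{Div}), this gives
$\int\mathcal D\Phi\,d\lambda_\eps=O(\eps^d)$. Hence
$\int\mathcal D\Phi\,d\lambda=0$, and $\lambda$ is invariant under the flow.

\medskip
\noindent\emph{Step 4: conclusion.}
By (\ref{Dom}), $\lambda=\rho(v,Y)\,dv\,d\nu_c(Y)$ for some bounded $\rho$. Let $e_0$
run through a countable dense subset of $E_c$. For almost every $v$, the function
$\rho(v,\cdot)$ is invariant under all the corresponding maps
$(u(b_{c'}(v,e(v))))_{c'}$. By Lemma \ref{L-Gen}(ii), one of these $e_0$ has
$b_{c'}(v,e(v))\ne0$ for $c'=c$ and for every $c'\sim c$. Its map is ergodic for
$\nu_c$, by (b). Therefore $\rho$ does not depend on $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-Main}]
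By Proposition \ref{P-Indep} and Lemma \ref{L-Reg}, the sequence
$(t_k,Z_\eps(t_k))_{0\le k\le n}$ converges in law, for every $n$, to the
corresponding sequence for $Z$. By (\ref{Flux}), the mean number of collisions before
time $t_*$ is at most $Ct_*$, uniformly in $\eps$. The limit process thus satisfies
$\mathbf P(t_n<t_*)\le Ct_*/n$, and its jump times tend to infinity. They are
distinct, and both processes follow the same motion between jumps. Convergence for
the Skorokhod topology follows.

For (\ref{Positions}), it remains to show that the time integral of
$\varphi-\bar\varphi$ tends to $0$ in mean. The speed is bounded, and the density of
$(x_\eps(t),v_\eps(t))$ is bounded uniformly in $t$ and $\eps$. By approximation in
$L^1$, it is enough to treat $e^{ik\cdot x}\psi(v)$, where $k\ne0$ and $\psi$ is
bounded and vanishes near $\{k\cdot v=0\}$. Each flight contributes $O(\eps^{d-1})$
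to the integral of such a function, and the mean number of flights is bounded.
\end{proof}

\section{The comparison with Kac's walk}

In this section the $N$ spheres have mass $1$ and move in $\R^d/\Z^d$, and $v_i$
denotes the velocity of the $i$-th sphere. Then $a_{ij}(v)=|v_i-v_j|$. If both $p$
and $p_0$ are replaced by $e^{-\kappa s}$, the clocks have no memory. The velocities
then perform Kac's walk: each pair collides at rate $\kappa|v_i-v_j|$, with a uniform
impact parameter.

This is not the true limit, for any $N$. Given the initial velocities, Theorem
\ref{T-Main} yields
\[
\mathbf P(t_1>t)=\prod_{i<j}S(|v_i-v_j|\,t).
\]
Since $S(\ell)$ is of order $1/\ell$ for large $\ell$ \cite{BGW,GW,MS3}, this
probability decays like $t^{-N(N-1)/2}$. For a time-homogeneous Markov jump process
on the velocities it would decay exponentially.

Nevertheless the two laws are comparable, uniformly in $N$, over any bounded number
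of collisions per sphere. These take a time of order $1/N$.

\begin{theorem}\label{T-Kac}
Let $\mathbf P_v$ and $\mathbf P_v^{Kac}$ be the laws of the velocity path on
$[0,t_*/N]$ for the limit process and for Kac's walk, both started from $v$. For all
$N\ge2$, all $t_*>0$ and almost every $v$,
\[
\mathbf P_v\le e^{2\beta+\beta^2/2}\,\mathbf P_v^{Kac},\qquad\text{where }
\beta=\kappa t_*\Bigl(\frac1N\sum_i|v_i|^2\Bigr)^{1/2}.
\]
\end{theorem}

\begin{proof}
Put $t=t_*/N$ and $\mathcal E=N^{-1}\sum_i|v_i|^2$, which is conserved. Fix the list
$(t_k,c_k,h_k)_{k\le n}$ of all collisions in $[0,t]$. This list determines when each
clock is drawn. It also determines the amount $\ell$ by which the clock runs down
before it rings, is redrawn, or reaches time $t$.

With respect to $\prod_ka_{c_k}\,dt_k\,dh_k$, the density of the list is a product
over all these clocks. A clock which rings contributes $p(\ell,h_k)$ or
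$p_0(\ell,h_k|h^+)$. Any other clock contributes the probability that its first
coordinate was drawn larger than $\ell$. For Kac's walk every factor is
$e^{-\kappa\ell}$.

By (\ref{Bounds}), the ratio of corresponding factors is always at most
$e^{\kappa\ell}$. For a clock drawn from $p$ which does not ring, it is at most
$e^{\kappa\ell}/(1+\kappa\ell)\le e^{\kappa^2\ell^2/2}$.

A running clock of the pair $(i,j)$ can go on to ring only if $j$ is the next partner
of $i$. It can have been drawn from $p_0$ only if $j$ was the last partner of $i$. At
any time, each of these two families of clocks therefore consists of disjoint pairs.
The speeds in each family add up to at most $\sum_i|v_i|\le N\sqrt{\mathcal E}$. The
sum of $\kappa\ell$ over both families is thus at most
$2\kappa tN\sqrt{\mathcal E}=2\beta$.

Every clock runs for a time at most $t$. Summing over all clocks, we get
\[
\kappa^2\sum\ell^2\le\kappa^2t\int_0^t\sum_{i<j}|v_i-v_j|^2\,dt'
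\le\kappa^2t^2N^2\mathcal E=\beta^2 .
\]
Multiplying the ratios gives the result.
\end{proof}

At bounded energy per sphere, every upper bound on a probability for Kac's walk thus
holds for the limit process, up to a constant factor. This applies for instance to
the law of large numbers for the empirical measure \cite{Sznitman}. Here $\eps\to0$
is taken before $N\to\infty$; Theorem \ref{T-Main} itself comes with no rate.

\section{The ergodic hypothesis for small spheres}

Hard spheres in a torus are ergodic once the trivial first integrals are fixed
\cite{SimTorus}. In a box, ergodicity was proved for two spheres in \cite{SimBox},
and as far as we know it is open for $N\ge3$.

Call the billiard (\ref{Table}) \emph{transitive} if the closed group generated by
the rotation groups $SO(E_c)$ acts transitively on the unit sphere of $\R^D$.
Sim\'anyi and Sz\'asz \cite{SS} conjectured that transitive cylindric billiards are
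ergodic. We do not prove this for fixed $\eps$. We prove that its conclusion holds
asymptotically for each continuous observable.

\begin{theorem}\label{T-Erg}
Suppose that the billiard is transitive. This is so for $N\ge2$ spheres of any masses
in a box. Let $\varphi$ be continuous on $\T\times\mathbf S^{D-1}$, with mean
$\langle\varphi\rangle$, and let $\varphi^*_\eps$ be its infinite-time average along
the flow. Then
\[
\int_{Q_\eps\times\mathbf S^{D-1}}|\varphi_\eps^*-\langle\varphi\rangle|^2\,dx\,dv
\longrightarrow0\qquad\text{as }\eps\to0 .
\]
\end{theorem}

\begin{proof}
We first check that the box is transitive. The tangent space at $v$ to the orbit of
the group contains every $E_c(v)$. Let $y$ be orthogonal to all these spaces. Then
$\pi_cy$ is parallel to $\pi_cv$ for each $c$. In the physical coordinates of the
spheres this reads
\[
y_i-\sigma y_j=\alpha_{ij\sigma}(v_i-\sigma v_j).
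\]
For generic $v$, two matrices $\sigma$ with a common diagonal entry give the same
$\alpha_{ij\sigma}$. As $d\ge2$, this number does not depend on $\sigma$. Hence
$y_i=\alpha_{ij}v_i$ and $y_j=\alpha_{ij}v_j$, so that $y\in\R v$. The orbit of $v$
is then open in its sphere. It is also compact, so it is the whole sphere.

Now consider any transitive billiard. The graph $\sim$ is connected, because the
$E_c$ in one component span an invariant subspace. Extend $\varphi$ as a function of
$(x,v/|v|)$, and let $f^{in}$ be uniform on $\T\times\{1\le|v|\le2\}$. Then $Z_\eps$
is stationary, and so is $Z$. The $L^2$ norm of
$\varphi^*_\eps-\langle\varphi\rangle$ is at most that of
$t_*^{-1}\int_0^{t_*}\varphi\,dt-\langle\varphi\rangle$, for any $t_*$. In view of
(\ref{Positions}), it suffices to prove that the infinite-time average $\varphi^*$ of
$\bar\varphi(v(t))$ equals $\langle\varphi\rangle$ almost surely.

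Let $g(Z)$ be the expectation of $\varphi^*$ for the process started from the state
$Z$. The martingale $g(Z(t))$ converges to $\varphi^*$ in $L^2$. By stationarity, its
distance to $\varphi^*$ does not depend on $t$. Using also the Markov property at the
jump times, we get
\begin{equation}\label{Const}
\varphi^*=g(Z(0))=g(Z(t_n))\quad\text{almost surely, for all }n.
\end{equation}
By (\ref{Bounds}), there is an $s_0>0$ such that $p$ and $p_0$ are positive on
$(0,2s_0)\times B$. Let $\gamma(v)$ be the Lebesgue mean of $g(v,\cdot)$ over
$\mathcal U=((0,s_0)\times B)^{\cC}$.

Condition on $Z(0)$. This fixes the first cylinder $c_1$ and the outgoing velocity
$w$ of the first collision. Given $c\in\cC$, choose a sequence $c_1,\dots,c_n=c$,
with $n\ge2$, which visits all of $\cC$ and has $c_{k+1}=c_k$ or $c_{k+1}\sim c_k$.
The clock of $c_{k+1}$ is then redrawn at the $k$-th collision, and every clock is
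redrawn at least once.

Consider the paths on which collisions $2,\dots,n$ follow this sequence within a very
short time. Take that time so short that no remaining initial clock can ring and no
new clock runs down by as much as $s_0$. Such paths have positive density for all
impact parameters and all final clocks in $\mathcal U$. Also, a uniform impact
parameter gives the outgoing direction in $E_{c_k}$ a law equivalent to the uniform
one. Hence (\ref{Const}) implies
\begin{equation}\label{Gamma}
\gamma(O_n\cdots O_2w)=g(Z(0))\quad\text{for Haar-almost all }O_k\in SO(E_{c_k}).
\end{equation}

When $Z(0)$ is random, the law of $O_n\cdots O_2w$ is equivalent to Lebesgue measure
on the shell $1\le|v|\le2$. Replacing $O_n$ by $OO_n$ in (\ref{Gamma}) shows that
$\gamma\circ O=\gamma$ almost everywhere, for each $O\in SO(E_c)$ and each $c$. The
rotations with this property form a closed group. By transitivity, $\gamma$ is
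radial. So $\varphi^*$ is a function of the conserved speed $|v|$. It therefore
equals its conditional expectation given $|v|$, which is $\langle\varphi\rangle$.
\end{proof}

\end{document}
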